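\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{\,{\rm d}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dv}{\mathop{\rm div}}
\newcommand{\lin}{{\rm lin}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\MM}{{\cal M}}
\newcommand{\NN}{{\cal N}}
\newcommand{\OO}{{\cal O}}
\newcommand{\bE}{{\bf E}}
\newcommand{\bD}{{\bf D}}
\newcommand{\bI}{{\bf I}}
\newcommand{\bM}{{\bf M}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bw}{{\bf w}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\proof}{{\noindent\bf Proof:\ }}
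\def\QED{\mbox{}\hfill$\Box$\medskip}

\begin{document}

\title{Global convergence to travelling fronts for gradient systems in
several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study localized solutions of the system $u_t=\Delta u-\nabla V(u)$ in
$\real^d$, without symmetry and without comparison principle. The fastest
planar fronts, which may be bistable or pushed, are assumed to be
nondegenerate. We prove that a solution which spreads faster than all other
fronts converges in almost every direction $\theta$ to one of the fastest
ones, located at distance $ct-\frac{d-1}{c}\log t+\xi_0(\theta)$ from the
origin. Exceptional directions do occur. The proof combines exponentially
weighted energies with a frequency function.
\end{abstract}

\section{Introduction}\label{intro}

This paper is about the growth of a droplet in a reaction-diffusion system.
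When a localized disturbance of a homogeneous equilibrium spreads in
$\real^d$, one expects it to become round, and to look near its boundary like
a planar travelling front. For nonnegative solutions of scalar bistable
equations this is well understood. After the one-dimensional theorem of Fife
\& McLeod \cite{FM}, the spreading speed was found by Aronson \& Weinberger
\cite{AW}, the shape by Jones \cite{Jo}, and the logarithmic delay due to
curvature by Uchiyama \cite{Uc}. Convergence to a front with a
direction-dependent shift was proved by Yagisita \cite{Ya} and Roussier
\cite{Ro} for nearly radial data, and by Du \& Matano \cite{DM} and Roquejoffre
\& Roussier-Michon \cite{RR} without symmetry. The global results in this list
depend on comparison or reflection arguments, which are not available for
general systems.

Gallay \& Risler \cite{GR} showed that, on the real line, the maximum
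principle can be replaced by the energies associated with moving frames, see
also \cite{Mu,LMN,MN}. This approach applies to gradient systems on the line,
for bistable \cite{R1,R2} and for pushed fronts \cite{OR}. In higher
dimensions, Risler has treated the radially symmetric solutions \cite{R3},
leaving open the logarithmic correction, and the solutions which do not spread
\cite{R4}. We consider here spreading solutions, with no symmetry, of
\begin{equation}\label{equ}
 u_t=\Delta u-\nabla V(u)~,\qquad x\in\real^d~,\quad u(x,t)\in\real^N~,
\end{equation}
where $d\ge2$, $N\ge1$, and $V\in{\cal C}^\infty(\real^N)$ satisfies
\begin{equation}\label{coercive}
 \liminf_{|u|\to\infty}\ |u|^{-2}\,u\cdot\nabla V(u)>0~.
\end{equation}

For $\gamma>0$, let $L^2_\gamma$ and $H^1_\gamma$ be the spaces of functions
$a:\real\to\real^N$ such that $\e^{\gamma\xi/2}a$ belongs to $L^2$ and $H^1$,
respectively. If $m$ is a critical point of $V$ and $\mu$ is the lowest
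eigenvalue of $D^2V(m)$, we set $c_\lin(m)=2\sqrt{\max(0,-\mu)}$. A {\em front
invading $m$} with speed $\gamma>c_\lin(m)$ is a bounded nonconstant solution
of
\begin{equation}\label{front}
 \phi''+\gamma\phi'=\nabla V(\phi)~,\qquad \phi-m\in H^1_\gamma~.
\end{equation}
If $m$ is a nondegenerate minimum, the last condition just means that
$\phi(+\infty)=m$. If $m$ is unstable, it selects the pushed fronts. Let $c(m)$
be the supremum of $c_\lin(m)$ and of the speeds of these fronts. We make two
assumptions.

\begin{itemize}
\item[{\bf H1:}] {\em $V(0)=0$, $\nabla V(0)=0$, and $c:=c(0)>c_\lin(0)$.}
\item[{\bf H2:}] {\em Every front $\phi$ invading $0$ with speed $c$ converges
at $-\infty$ to a critical point $m$ with $c(m)<c$, and the only solutions
$h\in H^1_c$ of $h''+ch'=D^2V(\phi)h$ are the multiples of $\phi'$.}
\end{itemize}
Assumption H1 holds whenever $0$ is a local but not a global minimum. For a
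generic potential, the fronts invading a minimum are bistable and transverse
\cite{JR}. In that situation H2 reduces to the inequality $c(m)<c$, which is
automatic if $m$ is a global minimum.

We denote by $c_0$ the supremum of $c_\lin(0)$ and of those speeds of fronts
invading $0$ which are smaller than $c$. As in \cite{R4}, the {\em invasion
speed} $c_\inv$ of a solution is the infimum of all $\gamma>0$ such that
$\sup_{|x|\ge\gamma t}|u(x,t)|\to0$ as $t\to\infty$. Let $\sph$ be the unit
sphere of $\real^d$, and
$$
 R(t)=ct-\frac{d-1}{c}\log t~.
$$

\begin{theorem}\label{thm1}
Assume \eqref{coercive}, H1 and H2. Then $c_0<c$, and up to translations there
are finitely many fronts $\phi_1,\dots,\phi_J$ invading $0$ with speed $c$.
Let $u$ be a solution of \eqref{equ} with continuous initial data satisfying
$|u_0(x)|\le C\e^{-a|x|^2}$ for some $a>0$, and suppose that $c_\inv>c_0$.
Then there exist a measurable map $j:\sph\to\{1,\dots,J\}$ and a function
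$\xi_0\in L^1(\sph)$, bounded from above, such that the fronts
$\phi_\theta=\phi_{j(\theta)}(\cdot-\xi_0(\theta))$ have the following
properties.

\smallskip\noindent{\rm i)} For almost every $\theta\in\sph$, locally
uniformly in $x\in\real^d$,
$$
 u(R(t)\theta+x,t)\longrightarrow\phi_\theta(x\cdot\theta)
 \qquad\hbox{as }t\to\infty~.
$$
{\rm ii)} For some $\beta>0$,
$$
 \int_\sph\int_\real\e^{c\xi}\,\bigl|u((R(t)+\xi)\theta,t)-\phi_\theta(\xi)
 \bigr|^2\d\xi\d\theta=\OO(t^{-\beta})~.
$$
{\rm iii)} For large $t$ and all $x$, one has
$|u(x,t)|\le C\e^{-c(|x|-R(t))/2}$. If $\epsilon>0$ is small, the convex hull of
$\{x:|u(x,t)|\ge\epsilon\}$ contains the ball $\{|x|\le ct-C\log t\}$ for
large $t$.
\end{theorem}

The condition $c_\inv>c_0$ cannot be dropped, since small data may die out. We
shall see that it holds if and only if
\begin{equation}\label{flat}
 \bE_{\gamma,\nu}(t)=\int_{\real^d}\e^{\gamma(x\cdot\nu-\gamma t)}
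 \Bigl(\frac12|\nabla u|^2+V(u)\Bigr)\d x
\end{equation}
is negative for some $\gamma\in(c_0,c)$, some $\nu\in\sph$ and some $t$. A
single sufficiently wide piece of front therefore forces convergence in almost
all directions. If the front speed is unique, as in \cite{GR}, all localized
solutions are covered:

\begin{corollary}\label{cor1}
Assume \eqref{coercive}, H1 and H2. Suppose that $0$ is a nondegenerate local
minimum and that all fronts invading $0$ have the same speed. If $u_0$ is
continuous and $|u_0(x)|\le C\e^{-a|x|^2}$, then either $c_\inv=0$ and
$\sup_x|u_t(x,t)|\to0$, or the conclusions of Theorem~\ref{thm1} hold.
\end{corollary}

Indeed $c_0=0$ here, and by the main theorem of \cite{R4}, $u_t\to0$ uniformly
for any solution which tends to a nondegenerate minimum at spatial infinity
and has zero invasion speed. For radial solutions, Theorem~\ref{thm1} gives
the logarithmic correction suggested in \cite{R3} for the leading front, when
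that front has maximal speed. For general solutions there is a real difference
with the classical theory. Defects may stay attached to the boundary of the
droplet for all times, and ``almost every'' cannot be replaced by ``every'',
see Remark~\ref{example}.

The idea of the proof is the following. Let $n=d-1$ and write $x=(x_1,y)$ with
$y\in\real^n$. If $u$ is close to a front located at $x_1=ct+\sigma(y,t)$,
then $z=\e^{c\sigma/2}$ formally solves the heat equation in $\real^n$. The
heat kernel corresponds to $\sigma=-\frac nc\log t-|y|^2/(2ct)$, which is the
osculating paraboloid of the sphere of radius $R(t)$. This suggests inserting
the weight $\e^{|y|^2/4t}$ of self-similar variables \cite{EK} in
\eqref{flat}. The resulting energy is still monotone, and its ratio to a
suitable mass behaves like the frequency functions of Almgren \cite{Al} and
Poon \cite{Po}. A bound on the frequency says that $z$ is not too small.

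The difficulty is that we do not know a priori that $u$ is close to a front,
and near defects it never is. The key estimate, Proposition~\ref{key}, shows
nevertheless that almost all the energy is carried by the transverse
derivatives. It is inspired by the regularity theory of strongly competing
systems \cite{CL}, the cone of translated fronts playing the role of the
singular target.

Let us indicate what is not proved. The estimate just mentioned uses the fact
that fronts of maximal speed minimize the energy, so we say nothing about
solutions with $0<c_\inv\le c_0$. These include the pulled fronts. We do not
describe the solution far behind the front, where further invasions may take
place. Finally, the rapid decay of $u_0$ is needed to use our weights without
truncation.

Section~\ref{prelim} contains the one-dimensional estimates and the energy
identities, and Section~\ref{static} the key estimate. In Section~\ref{speed}
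we prove that the solution spreads at speed $c$ in all directions. The
frequency is bounded in Section~\ref{position}, and the proof of
Theorem~\ref{thm1} is completed in Section~\ref{conv}.

\section{Preliminary estimates}\label{prelim}

The letters $C$ and $\kappa$ denote positive constants, respectively large and
small, which may change from line to line. We write $X\approx Y$ if
$\kappa Y\le X\le CY$. By \eqref{coercive}, bounded initial data give rise to
global bounded solutions, and all fronts take their values in a fixed ball.

\medskip\noindent{\bf Energy of profiles:} A {\em profile} is a bounded
function $a\in H^1_\gamma$. Its energy is
$$
 \EE_\gamma[a]=\int_\real\e^{\gamma\xi}\Bigl(\frac12|a'|^2+V(a)\Bigr)\d\xi~.
$$
We use three facts from \cite{Mu,GR,LMN}. The first is Poincar\'e's inequality
\begin{equation}\label{poincare}
 \int_{\bar\xi}^\infty\e^{\gamma\xi}|a'|^2\d\xi\ge\frac{\gamma^2}4
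 \int_{\bar\xi}^\infty\e^{\gamma\xi}|a|^2\d\xi~,\qquad-\infty\le\bar\xi<\infty~.
\end{equation}
The other two follow from an integration by parts and a change of variables.
If $a\in H^1_\gamma$ is smooth with $a'\in H^1_\gamma$, and if
$a(\xi)=\tilde a(\gamma\xi/\tilde\gamma)$, then
\begin{align}
 \gamma\EE_\gamma[a]&=\int\e^{\gamma\xi}a'\cdot(a''+\gamma a'-\nabla V(a))\d\xi~,
 \label{poho}\\
 \EE_\gamma[a]&=\frac{\tilde\gamma}\gamma\,\EE_{\tilde\gamma}[\tilde a]
 +\frac{\gamma^2-\tilde\gamma^2}{2\gamma^2}\int\e^{\gamma\xi}|a'|^2\d\xi~.
 \label{dilate}
\end{align}
The second identity holds for every profile.

Given $\gamma_0>c_\lin(0)$, we choose $\gamma_1<\gamma_0$ and $\epsilon>0$ such
that $D^2V(u)\ge-\gamma_1^2/4$ for $|u|\le\epsilon$. If $\gamma\ge\gamma_0$ and
$|a|\le\epsilon$ on $(\bar\xi,\infty)$, then by \eqref{poincare}
\begin{equation}\label{tail}
 \int_{\bar\xi}^\infty\e^{\gamma\xi}\bigl(|a'|^2+W(a)\bigr)\d\xi\ge\kappa
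 \int_{\bar\xi}^\infty\e^{\gamma\xi}|a'|^2\d\xi~,\qquad
 W(a)=2V(a)\hbox{ or }a\cdot\nabla V(a)~.
\end{equation}
A point where $|a|\ge\epsilon$ is said to be {\em invaded}, and the largest
one is the {\em invasion point} of $a$.

The next lemma is essentially known \cite{LMN,OR}. It does not use H1 or H2,
so it applies to every critical point in place of $0$.

\begin{lemma}\label{speedlem}
{\rm a)} Suppose that $\gamma>c_\lin(0)$ and $\EE_\gamma\ge0$. Let $a_j\ne0$ be
uniformly bounded profiles with
$\EE_\gamma[a_j]\le o(\|a_j'\|_{L^2_\gamma}^2)$. After translations, a
subsequence converges in $H^1_\gamma$ to a front with speed $\gamma$.\\
{\rm b)} The speed $c(0)$ is finite, and it is the speed of a front if
$c(0)>c_\lin(0)$. One has $\EE_\gamma\ge0$ for all positive $\gamma\ge c(0)$.
\end{lemma}

\proof a) By \eqref{tail}, $a_j$ has an invasion point for large $j$. We place
it at the origin. Then $\EE_\gamma[a_j]\ge\kappa\|a_j'\|_{L^2_\gamma}^2-C$, so
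that $a_j$ is bounded in $H^1_\gamma$ and $\EE_\gamma[a_j]\to0$. Let $\phi$ be a
weak limit, so that $|\phi(0)|=\epsilon$. The energy is the sum of the coercive
quadratic form $\int\e^{\gamma\xi}(|a'|^2/2-\gamma_1^2|a|^2/8)$ and of an
integral to which Fatou's lemma applies. As $\EE_\gamma[\phi]\ge0$, both terms
converge. Thus the convergence is strong, and $\phi$ is a minimizer, hence a
front.

b) Let $c_*$ be the infimum of all $\gamma>c_\lin(0)$ such that
$\EE_\gamma\ge0$. It is finite because $V(u)\ge-C|u|^2$. By \eqref{dilate},
$\EE_\gamma\ge0$ for all positive $\gamma\ge c_*$. A front has zero energy by
\eqref{poho}, so its speed is at most $c_*$ by \eqref{dilate}. If
$c_*>c_\lin(0)$, take profiles of negative energy for speeds
$\gamma_j\uparrow c_*$. Projecting their values on a fixed large ball lowers
the energy. After dilation they satisfy the assumption of a) with
$\gamma=c_*$. Hence $c_*=c(0)$. \QED

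From now on H1 and H2 are assumed, and $\EE=\EE_c$. We denote by
$\la\cdot,\cdot\ra$ and $\|\cdot\|$ the scalar product and the norm of $L^2_c$,
and we equip $H^1_c$ with the norm $\|a'\|$. Let $\FF$ consist of $0$ and of all
fronts invading $0$ with speed $c$. For such a front, $\e^{c\xi/2}\phi$ solves
a linear equation $g''=(c^2/4+D^2V(0)+o(1))g$ near $+\infty$. Therefore $\phi$
and its derivatives are $\OO(\e^{-\lambda\xi})$ for some $\lambda>c/2$. At
$-\infty$ the derivatives of $\phi$ tend to zero. Consider
$$
 Q(h)=\int\e^{c\xi}\bigl(|h'|^2+D^2V(\phi)h\cdot h\bigr)\d\xi~.
$$
This form is nonnegative, since $\phi$ is a minimizer. Its essential spectrum
is positive, since $c$ exceeds $c_\lin(0)$ and $c_\lin(m)$. So H2 gives
\begin{equation}\label{gap}
 Q(h)\ge\kappa\|h'\|^2-C\la h,\phi'\ra^2/\|\phi'\|^2~.
\end{equation}

\begin{lemma}\label{coerc}
Consider profiles bounded by a fixed constant.\\
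{\rm a)} For each front $\phi\in\FF$ there are $\ell,\delta>0$ such that
$\EE[\phi+h]\ge\kappa\|h'\|^2$ whenever $\la h,\phi'\ra=0$ and $|h|\le\delta$ on
$[-2\ell,\infty)$.\\
{\rm b)} Up to translations $\FF$ is finite, and
$\EE[a]\ge\kappa\,{\rm dist}_{H^1_c}(a,\FF)^2$.
\end{lemma}

\proof a) We have $\EE[\phi+h]=\int\e^{c\xi}(|h'|^2/2+U(\xi,h))\d\xi$, where
$$
 U(\xi,h)=V(\phi+h)-V(\phi)-\nabla V(\phi)\cdot h~.
$$
Take $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $[-\ell,\infty)$, $\chi_2=1$ on
$(-\infty,-2\ell]$, and $|\chi_i'|\le C/\ell$. On the support of $\chi_1$, the
function $U$ is quadratic up to an error $C\delta|h|^2$. On the support of
$\chi_2$, it equals $V(m+h)-V(m)$ up to an error $C|\phi-m||h|^2$. As
$\ell\to\infty$ and $\delta\to0$ we thus have
$$
 \EE[\phi+h]\ge\frac12Q(\chi_1h)+\int\e^{c\xi}\Bigl(\frac12|(\chi_2h)'|^2
 +V(m+\chi_2h)-V(m)\Bigr)\d\xi-o(1)\|h\|^2~.
$$
The integral is at least $\kappa\|(\chi_2h)'\|^2$, by Lemma~\ref{speedlem} at
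the point $m$, identity \eqref{dilate}, and $c(m)<c$. Since
$\la\chi_1h,\phi'\ra=o(1)\|h\|$, the claim follows from \eqref{gap}.

b) If one of the assertions fails, Lemma~\ref{speedlem} provides a sequence of
counterexamples $a_j$ converging in $H^1_c$ to a front $\phi$. After small
translations, $\la a_j-\phi,\phi'\ra=0$. This contradicts a). \QED

We also need a replacement for $\|a\|^2$ whose gradient on $\FF$ is the
generator of translations.

\begin{lemma}\label{mass}
There is a function $\MM:L^2_c\to\real$ with Lipschitz gradient such that
$\MM[a]\approx\|a\|^2$. For profiles bounded by a fixed constant,
$G=\nabla\MM[a]+ca'$ satisfies
\begin{equation}\label{Gprop}
 \|G\|^2\le C\EE[a]~,\qquad\la G,a'\ra=c\,(\|a'\|^2-\MM[a])~.
\end{equation}
\end{lemma}

\proof For a front $\phi\in\FF$, let $\phi^\sigma=\phi(\cdot-\sigma)$. On the
tube $\bigcup_\sigma\{\|a-\phi^\sigma\|<\delta\e^{c\sigma/2}\}$, with $\delta$
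small, the condition $\la a-\phi^\sigma,(\phi^\sigma)'\ra=0$ defines a smooth
function $\sigma(a)$. Distinct tubes are disjoint. On each of them we set
$$
 \MM[a]=\|a\|^2+\chi\bigl(\e^{-c\sigma}\|a-\phi^\sigma\|^2\bigr)
 \bigl(\|(\phi^\sigma)'\|^2-\|a\|^2\bigr)~,\qquad\sigma=\sigma(a)~,
$$
where $\chi$ is a cutoff with small support, equal to $1$ near $0$. Elsewhere
we set $\MM[a]=\|a\|^2$. Then $\MM[a(\cdot-\sigma)]=\e^{c\sigma}\MM[a]$. This
shows that the second derivative of $\MM$ is bounded, and that
$\la\nabla\MM,a'\ra=-c\MM$. At $a=\phi$ we have $\nabla\sigma=-\phi'/\|\phi'\|^2$,
hence $\nabla\MM=-c\phi'$. So $G$ vanishes on $\FF$ and is Lipschitz from
$H^1_c$ to $L^2_c$, and Lemma~\ref{coerc} applies. \QED

\noindent{\bf Weighted energies:} Let $u$ be a solution with initial data as
in Theorem~\ref{thm1}. After one unit of time all its derivatives are bounded
and have Gaussian decay. Shifting the time origin changes $R(t)$ by a constant
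plus $\OO(1/t)$, which does not affect the theorem. We may thus assume that the
derivatives are bounded for $t\ge t_*$, where $t_*\ge1$ is so large that
\begin{equation}\label{init}
 \int\e^{\gamma x\cdot\nu}(|u|^2+|\nabla u|^2)(x,t_*)\d x\le
 C\e^{\gamma^2t_*/2}\qquad\hbox{for all }\gamma>0~,\ \nu\in\sph~.
\end{equation}

Once a direction $\nu$ is chosen, we write $x=(x_1,y)$ with $x_1=x\cdot\nu$,
and $u_1=\partial_{x_1}u$. Let $e=\frac12|\nabla u|^2+V(u)$. Given a weight
$\e^{\Phi(x,t)}$, we set $F=u_t+\nabla\Phi\cdot\nabla u$ and
$$
 \bE=\int\e^\Phi e~,\quad\bD=\int\e^\Phi|F|^2~,\quad
 \bI=\int\e^\Phi|u_1|^2~,\quad\bp=\frac12\int\e^\Phi|\nabla_yu|^2~.
$$
Equation \eqref{equ} implies
$\partial_je=\partial_i(\partial_iu\cdot\partial_ju)-u_t\cdot\partial_ju$, with
summation over repeated indices. Hence, for a vector field $X$,
\begin{equation}\label{stress}
 \int\e^\Phi(\dv X+X\cdot\nabla\Phi)\,e=\int\e^\Phi\bigl(\partial_iX_j\,
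 \partial_iu\cdot\partial_ju+(X\cdot\nabla u)\cdot F\bigr)~.
\end{equation}
Combining the case $X=\nabla\Phi$ with $e_t=\dv(u_t\cdot\nabla u)-|u_t|^2$, we
obtain a formula of the type introduced in \cite{St,Ha}:
\begin{equation}\label{monot}
 \bE'=-\bD-\int\e^\Phi\partial_i\partial_j\Phi\ \partial_iu\cdot\partial_ju
 +\int\e^\Phi(\Phi_t+\Delta\Phi+|\nabla\Phi|^2)\,e~.
\end{equation}
In particular the energy \eqref{flat} satisfies $\bE_{\gamma,\nu}'=-\bD$.

\begin{lemma}\label{apriori}
{\rm a)} For $t\ge t_*+1$ and $j\ge0$,
\begin{equation}\label{gauss}
 |\nabla^ju(x,t)|^2\le C_j\,t\exp\Bigl(\frac{c^2t^2-|x|^2}{2t}+\frac{|x|}t\Bigr)~.
\end{equation}
In particular, invaded points satisfy $|x|\le ct+C\log t$ for large $t$.\\
{\rm b)} If $\bE_{\gamma,\nu}(t)\ge0$ for all $t\ge t_*$, and $\gamma'>\gamma$,
then $\sup_{x\cdot\nu\ge\gamma't}|u|\to0$, at a rate independent of $\nu$.
\end{lemma}

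\proof We use the weight of \eqref{flat}. Let $\gamma>c$. By \eqref{dilate} on
each line, $\bE\ge\bp+\frac{\gamma^2-c^2}{2\gamma^2}\bI$. By \eqref{stress} with
$X=\nu$, $\gamma^2\bE^2\le\bI\bD$. Hence $\bD\ge\frac12(\gamma^2-c^2)\bE$, and
\eqref{init} gives $\bE(t)\le C\e^{-(\gamma^2-c^2)t/2}$. With \eqref{poincare},
$$
 \int\e^{\gamma x\cdot\nu}|u|^2\d x\le
 \frac{C\gamma^2}{\gamma^2-c^2}\,\e^{(\gamma^2+c^2)t/2}~.
$$
If $|x|\ge ct+1$, we take $\gamma\nu=x/t$ and apply interior parabolic estimates
on $B_1(x)\times[t-1,t]$. If $|x|\le ct+1$, \eqref{gauss} is trivial.

For b), the function $H=(\int\e^\Phi|u|^2)^{1/2}$ satisfies $H'\le\bD^{1/2}$.
Since $\int_{t_*}^\infty\bD\le\bE(t_*)$, we get $H\le C\sqrt t$. As $\nabla u$ is
bounded, the claim follows. \QED

The bound \eqref{gauss} justifies all integrations by parts made with the
Gaussian weights below.

\section{A bound on the longitudinal energy}\label{static}

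Time plays no role in this section. We consider a smooth function $v(\xi,y)$
on $\real\times\real^n$ with bounded derivatives of all orders. We assume that
$\e^{c\xi/2}v$ and its derivatives decay exponentially as $\xi\to+\infty$,
locally uniformly in $y$. The constants depend only on $V$, $d$, and the
uniform bounds on $v$ and its derivatives. The operators $\nabla$, $\dv$,
$\Delta$ act on $y$, and we set
$$
 f=v_{\xi\xi}+cv_\xi+\Delta v-\nabla V(v)~,\quad w(y)=\EE[v(\cdot,y)]~,\quad
 p(y)=\frac12\|\nabla v\|^2~,\quad E=w+p~,
$$
where $\nabla V$ keeps its usual meaning. Note that $w\ge0$, that
$\|v_\xi\|^2\le C(\|v\|^2+w)$, and that
\begin{equation}\label{ids}
 cE+\dv\la v_\xi,\nabla v\ra=\la v_\xi,f\ra~,\qquad
 \partial_jE=\partial_i\la\partial_iv,\partial_jv\ra-\la\partial_jv,f\ra~.
\end{equation}

\begin{proposition}\label{key}
There exist $\alpha\in(0,1)$ and $A\ge1$ such that, for all $L\ge2$ and all
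concentric balls $B_L\subset B_{4L}$ in $\real^n$,
$$
 \int_{B_L}w\le CL^{-\alpha}\int_{B_{4L}}E+CL^A\int_{B_{4L}}\|f\|^2~.
$$
\end{proposition}

For a function $g$ of $y$, let $\overline g(y)=\int_{B_1(y)}g$. We define
$Z\ge0$ by $Z^2=\overline{\|v\|^2}$, so that $|\nabla Z|^2\le2\overline E$. A
point is {\em regular} if $\overline E<\eta Z^2$, and {\em singular} otherwise.
The constant $\eta$ is fixed by the first lemma.

\begin{lemma}\label{regular}
If $\eta>0$ is small enough, then for every Lipschitz function $\zeta$ with
compact support in the regular set,
$$
 \int\zeta^2w\le C\int\zeta^2\|f\|^2+C\int|\nabla\zeta|^2E~.
$$
\end{lemma}

\proof {\em Step 1: decomposition.} Let $y_0$ be regular. After a translation
in $\xi$, we have $Z(y_0)=1$. By Poincar\'e's inequality in $y$, some
$y_1\in B_1(y_0)$ satisfies
$w(y_1)+\int_{B_1(y_0)}\|v-v(\cdot,y_1)\|^2\le C\eta$. By Lemma~\ref{coerc},
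there is a front $\phi\in\FF$ with $\|\phi\|\approx1$ and
$\int_{B_1(y_0)}\|v-\phi\|^2\le C\eta$. We interpolate on the cells
$(\xi,\xi+1)\times B_1(y_0)$, using the bounds on higher derivatives. For any
$\vartheta<1/2$, the function $v-\phi$ and its derivatives up to order two are
then bounded by $C(\eta\e^{-c\xi})^\vartheta$. The derivatives of $\phi$ decay
at a rate $\lambda>c/2$, so we may choose $\vartheta$ with
$\lambda+c\vartheta>c$. The scalar products of $v-\phi$ and $\nabla v$ with
these derivatives therefore tend to zero as $\eta\to0$, uniformly in
$y\in B_1(y_0)$.

The implicit function theorem now gives a smooth decomposition
$$
 v=\psi+h~,\qquad\psi(\xi,y)=\phi_j(\xi-\sigma(y))~,\qquad\la h,\psi'\ra=0~,
$$
where primes denote $\xi$-derivatives. By local uniqueness it is well defined
on the whole regular set, with $j$ locally constant. Let $z=\e^{c\sigma/2}$, so
that $\|\psi'\|\approx z$. Differentiating the orthogonality condition gives
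$\la\nabla v,\psi'\ra=-(\|\psi'\|^2-\la h,\psi''\ra)\nabla\sigma$.

Let $\delta>0$ be small. We choose $\ell\ge1/\delta$ so large that, on
$\{\xi\le\sigma-\ell\}$, the function $\psi'$ is bounded by $\delta$ and has
$L^2_c$ norm at most $\delta z$. If $\eta$ is then small enough, we have
$|h|\le\delta$ for $\xi\ge\sigma-2\ell$, and
$$
 |\nabla\sigma|\le\delta~,\quad|\la h,\psi''\ra|+|\la h,\psi'''\ra|\le\delta z^2~,
 \quad|\nabla z|^2\le Cp~,\quad w\approx\|h'\|^2~.
$$
The last estimate is Lemma~\ref{coerc}a). The constants below do not depend on
$\delta$.

{\em Step 2: the equation for $z$.} Let
$\NN=\nabla V(\psi+h)-\nabla V(\psi)-D^2V(\psi)h$, so that $|\NN|\le C|h|^2$.
Then
\begin{equation}\label{heq}
 h''+ch'-D^2V(\psi)h+\Delta h-\NN=g:=f+\psi'\Delta\sigma-\psi''|\nabla\sigma|^2~.
\end{equation}
We take the scalar product with $\psi'$. The first three terms disappear,
$|\la\NN,\psi'\ra|\le C\delta z\|h\|$, and
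\begin{align*}
 \la\Delta h,\psi'\ra&=2\la\nabla h,\psi''\ra\cdot\nabla\sigma
 +\la h,\psi''\ra\Delta\sigma-\la h,\psi'''\ra|\nabla\sigma|^2~,\\
 \la g,\psi'\ra&=\la f,\psi'\ra+\frac{2\|\psi'\|^2}{cz}\,\Delta z~.
\end{align*}
With $X^2=\|h'\|^2+\|\nabla h\|^2$ and $Y=|\nabla z|^2/z\approx z|\nabla\sigma|^2$,
we obtain
\begin{equation}\label{zeq}
 |\Delta z|\le C\|f\|+C\delta(X+Y)~,\qquad\|g\|\le C(\|f\|+Y+\delta X)~.
\end{equation}

{\em Step 3: the estimate for $h$.} Far behind the front $h$ need not be
small, so we first multiply \eqref{heq} by $h'$. With the expression of $w$ in
terms of $U$, this gives
$$
 c\Bigl(w+\frac12\|\nabla h\|^2\Bigr)+\dv\la h',\nabla h\ra
 =\la g,h'\ra-\la\NN,\psi'\ra~.
$$
Let $\chi=\chi(\xi-\sigma)$ be equal to $1$ for $\xi\ge\sigma-\ell$ and to $0$
for $\xi\le\sigma-2\ell$, with $|\chi'|\le C\delta$. Then
$|\la\NN,\psi'\ra|\le C\|\chi h\|^2+C\delta\|h\|^2$. Next we multiply
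\eqref{heq} by $\chi^2h$. We use \eqref{gap}, together with
$|\la\chi h,\psi'\ra|\le\delta z\|h\|$, $|\chi^2\NN|\le C\delta|h|$ and
$\la\nabla h,\nabla(\chi^2h)\ra\ge-C\delta\|h\|^2$, to get
$$
 \kappa\|\chi h\|^2\le\|g\|\|h\|+C\delta\|h\|^2+\dv\la\chi^2h,\nabla h\ra~.
$$
For small $\delta$ these relations and \eqref{zeq} yield
$X^2\le C(\|f\|^2+Y^2)+\dv J$, where $|J|\le CX\sqrt w$. Hence
\begin{equation}\label{Xest}
 \int\zeta^2X^2\le C\int\zeta^2(\|f\|^2+Y^2)+C\int|\nabla\zeta|^2w~.
\end{equation}

{\em Step 4: the quartic term.} As in \cite{LV}, we write
$\int\zeta^2Y^2=\int z^{-1}\dv(\zeta^2|\nabla z|^2\nabla z)$ and use the
Cauchy--Schwarz inequality. After a further integration by parts,
$$
 \int\zeta^2Y^2\le C\int\bigl(\zeta^2|\nabla^2z|^2+|\nabla\zeta|^2|\nabla z|^2\bigr)
 \le C\int\bigl(\zeta^2|\Delta z|^2+|\nabla\zeta|^2p\bigr)~.
$$
We insert \eqref{zeq} and combine with \eqref{Xest}. For small $\delta$ the
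terms $\delta^2(X^2+Y^2)$ are absorbed. Since $w\le CX^2$, the lemma follows.
\QED

The second lemma says that the energy grows at a definite rate around a
singular point. It rests on a monotonicity formula in the spirit of Weiss
\cite{We}.

\begin{lemma}\label{singular}
There is $\alpha_0\in(0,1)$ such that, if $y_0$ is singular, $L\ge1$ and
$A=3n+4$, then
$$
 \overline E(y_0)\le CL^{2-n-\alpha_0}\int_{B_L(y_0)}\bigl(E+L^A\|f\|^2\bigr)~.
$$
\end{lemma}

\proof Let $y_0=0$, $r=|y|$ and $D(r)=\int_{B_r}E$. We integrate the first
identity in \eqref{ids} over $B_r$, and the second one against $y_j$:
\begin{align*}
 cD&=-\int_{\partial B_r}\la v_\xi,v_r\ra+\int_{B_r}\la v_\xi,f\ra~,\\
 rD'&=(n-2)D+2\int_{B_r}w+r\int_{\partial B_r}\|v_r\|^2
 -\int_{B_r}\la y\cdot\nabla v,f\ra~.
\end{align*}
Define
$$
 W(r)=r^{2-n-\alpha_0}D(r)-\frac{\alpha_0}{c^2}\,r^{1-n-\alpha_0}
 \int_{\partial B_r}\MM[v]~,\qquad S=v_r+\frac{\alpha_0}{cr}\,v_\xi~.
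$$
Using the two identities, $\nabla\MM=G-cv_\xi$ and
$\MM=\|v_\xi\|^2-\la G,v_\xi\ra/c$, we find
$$
 r^{n+\alpha_0-2}W'=\frac2r\int_{B_r}w+\int_{\partial B_r}\Bigl(\|S\|^2
 -\frac{\alpha_0}{c^2r}\la G,S\ra\Bigr)
 -\frac1r\int_{B_r}\Bigl\la y\cdot\nabla v+\frac{\alpha_0}cv_\xi,f\Bigr\ra~.
$$
By \eqref{Gprop}, the boundary integral is at least
$-C_1\alpha_0^2r^{-2}\int_{\partial B_r}w$. We compensate for it by setting
$\widetilde W=W+C_1\alpha_0^2r^{-n-\alpha_0}\int_{B_r}w$. If
$C_1\alpha_0^2(n+1)\le2$, then for $1\le r\le L$
$$
 \widetilde W'\ge-CL\Bigl(\int_{B_L}(E+\|v\|^2)\Bigr)^{1/2}
 \Bigl(\int_{B_L}\|f\|^2\Bigr)^{1/2}~.
$$
Since the origin is singular, $\int_{B_1}\|v\|^2\le D(1)/\eta$. The trace
inequality gives $\int_{\partial B_1}\MM\le CD(1)$, so that
$\widetilde W(1)\ge D(1)/2$ for small $\alpha_0$. Poincar\'e's inequality gives
$\int_{B_L}\|v\|^2\le CL^{n+2}D(L)$. Finally
$\widetilde W(L)\le CL^{2-n-\alpha_0}D(L)$. We integrate from $1$ to $L$ and
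apply Young's inequality. \QED

\noindent{\bf Proof of Proposition~\ref{key}:} Let
$X=\int_{B_{4L}}(E+L^A\|f\|^2)$, which we may assume positive, and
$\mu^2=L^{2-n}X$. By Lemma~\ref{singular}, there is a level
$\lambda_0=CL^{-\alpha_0/2}\mu$ such that the points of $B_{3L}$ where
$Z>\lambda_0$ are regular, and such that
\begin{equation}\label{EZ}
 \overline E\le C(Z^2+\lambda_0^2)\quad\hbox{in }B_{3L}~.
\end{equation}

We first show that little energy lies in the region where $Z$ is small. Let
$\zeta_0$ be a cutoff supported in $B_{3L}$, equal to $1$ on $B_{2L}$, with
$|\nabla\zeta_0|\le C/L$. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to
$0$ on $[2,\infty)$. Set $H(\lambda)=\int_{\{Z\le\lambda\}}\zeta_0\overline E$.
We integrate the first identity in \eqref{ids} over unit balls, and test the
result with $\zeta_0\chi(Z/\lambda)$, where $\lambda\ge\lambda_0$. On the support
of this function, $\overline{\|v_\xi\|^2}\le C\lambda^2$ by \eqref{EZ}. Since
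$|\nabla Z|^2\le2\overline E$, we obtain
\begin{align*}
 H(\lambda)&\le C\bigl(H(2\lambda)-H(\lambda)\bigr)+C\lambda\int_{B_{3L}}
 \Bigl(L^{-1}\overline E^{\,1/2}+\overline{\|f\|^2}^{\,1/2}\Bigr)\\
 &\le C\bigl(H(2\lambda)-H(\lambda)\bigr)+C(\lambda/\mu)X~.
\end{align*}
Thus $H(\lambda)\le\vartheta H(2\lambda)+C(\lambda/\mu)X$ with $\vartheta<1$.
Iterating up to the level $\mu$, and using $H\le CX$, we find
$H(\lambda)\le C(\lambda/\mu)^{\alpha_1}X$ for some $\alpha_1\in(0,1)$ and all
$\lambda\ge\lambda_0$.

By \eqref{EZ}, $|\nabla Z|\le C(Z+\lambda_0)$. So if $y\in B_{3L/2}$ and
$Z(y)\le4\lambda_0$, then $Z\le C\lambda_0$ on $B_1(y)$. Consequently
$$
 \int_{B_{3L/2}\cap\{Z\le4\lambda_0\}}E\le CH(C\lambda_0)\le
 CL^{-\alpha_0\alpha_1/2}X~.
$$
Now apply Lemma~\ref{regular} with $\zeta=\zeta_1(1-\chi(Z/2\lambda_0))$, where
$\zeta_1$ is a cutoff between $B_L$ and $B_{3L/2}$. Here $|\nabla\zeta|\le C$
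everywhere, and $|\nabla\zeta|\le C/L$ where $Z>4\lambda_0$. The proposition
follows with $\alpha=\alpha_0\alpha_1/2$. \QED

\begin{corollary}\label{isolated}
One has $c_0<c$.
\end{corollary}

\proof A front $\psi$ with speed $\gamma<c$ close to $c$ decays at a rate
larger than $c/2$. So we may take $v(\xi,y)=\psi(\xi)$, for which
$f=(c-\gamma)\psi'$ and $E=w$. Proposition~\ref{key} with a large fixed $L$
gives $w\le C(c-\gamma)^2\|\psi'\|^2$. But $cw=(c-\gamma)\|\psi'\|^2$ by
\eqref{poho}. Hence $c-\gamma\ge\kappa$. \QED

Finally we insert the weight $\omega=\e^{|y|^2/4T}$. We assume that the
derivatives of $v$ are square integrable against $\e^{c\xi}\omega$ times any
power of $|y|$, and the same for $v$. Integrating $\|v\|^2$ against
$\dv(\omega y/2T)$ gives Hardy's inequality
\begin{equation}\label{hardy}
 \int\omega\,\frac{|y|^2}{T^2}\|v\|^2\le16\int\omega\|\nabla v\|^2~.
\end{equation}

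\begin{corollary}\label{weighted}
Let $\widetilde F=f+y\cdot\nabla v/(2T)$. For a smaller $\alpha>0$, and whenever
$0<\delta\le1$ and $T\ge1/\delta$,
$$
 \int\omega w\le C\delta^\alpha\int\omega E+C\delta^{-1}\int\omega\|\widetilde F\|^2~.
$$
\end{corollary}

\proof Write $\delta=\vartheta^3$ and $\vartheta=L^{-A}$. We may assume that
$L\ge2$, since $w\le E$. On balls of radius $4L$ centered in
$\{|y|\le2\vartheta T\}$, the weight varies by a bounded factor, and
$\|f\|^2\le2\|\widetilde F\|^2+C\vartheta^2p$. Averaging Proposition~\ref{key}
over such balls bounds $\int_{|y|\le\vartheta T}\omega w$ as required.

Next let $\zeta$ vanish for $|y|\le\vartheta T/2$ and equal $1$ for
$|y|\ge\vartheta T$, with $|\nabla\zeta|\le C/(\vartheta T)$. Set
$X^2=\int\omega\zeta^2E$ and $Y^2=\int\omega p$. Applying \eqref{hardy} to
$\zeta v$ and to $v$, we get
$$
 \Bigl(\int\omega\zeta^2\|v_\xi\|^2\Bigr)^{1/2}\le
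 C\vartheta^{-1}\bigl(X+\vartheta^{-2}T^{-1}Y\bigr)~.
$$
We test the identity
$c\omega E+\dv(\omega\la v_\xi,\nabla v\ra)=\omega\la v_\xi,\widetilde F\ra$ with
$\zeta^2$. This gives
$X^2\le C\vartheta^{-2}\int\omega\|\widetilde F\|^2+C\vartheta^{-4}T^{-2}Y^2$, and
$\vartheta^{-4}T^{-2}\le\vartheta^2$. \QED

\section{Existence of the invasion speed}\label{speed}

We return to the solution $u$. A negative energy in a frame of speed $\gamma_0$
forces invasion at least at that speed. We now show that, if the weight is
slightly curved, the frame can be accelerated up to the speed $c$ while the
energy stays negative.

\begin{proposition}\label{accel}
Let $\gamma_0\in(c_0,c)$ and $\nu\in\sph$. If $\bE_{\gamma_0,\nu}(t_0)<0$ for some
$t_0$, then for all large $t$ there is an invaded point with
$x\cdot\nu\ge ct-Ct^{1/4}$.
\end{proposition}

\proof We may assume that $t_0\ge t_*+1$. We use the weight
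$$
 \Phi=\gamma(P-b)~,\qquad P=x_1+\frac{|y|^2}{4\rho}~,
$$
where $\gamma,\rho,b$ depend on time. With
$\Theta=(c^2-\gamma^2)/(2\gamma^2)$ and $T=\rho/\gamma$, they are defined by
$\gamma(t_0)=\gamma_0$ and
\begin{equation}\label{odes}
 \rho'=\gamma~,\qquad\frac{\gamma'}\gamma=\frac{\Lambda\Theta}T~,\qquad
 b'=\gamma-\frac{C_2}\rho~.
\end{equation}
Here $\Lambda=\Lambda_0$ as long as $\Theta>\Theta_0$, and $\Lambda=3/4$
afterwards. We shall choose $\Theta_0$ small, $\Lambda_0$ small, $C_2$ large and
$\rho(t_0)$ large, in this order. In particular $\Lambda\Theta$ will be as small
as we wish. Then $T'=1-\Lambda\Theta\ge3/4$, so that $T\ge3t/4$ and
$\rho\ge\gamma_0t$.

As $\rho(t_0)\to\infty$, the integral $\int\e^{\gamma_0P}e$ at time $t_0$ has a
negative limit. We fix $b(t_0)$ by the condition $\bE(t_0)=-1$. It remains
bounded, so we may assume that $b\ge-\rho$. Our aim is to prove that
\begin{equation}\label{claim}
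 \bE'\le0\qquad\hbox{whenever }\bE\le-1/2~.
\end{equation}
We fix such a time. In Steps 1 and 2 the constants depend only on $V$, $u$ and
$\gamma_0$.

{\em Step 1: first bounds.} Let $v(\xi,y)=u(b+c\xi/\gamma,y)$ and
$\omega=\e^{|y|^2/4T}$. By \eqref{dilate},
\begin{equation}\label{split}
 \bE=\bw+\bp-\Theta\bI~,\qquad\bw=\frac c\gamma\int\omega w\d y\ge0~.
\end{equation}
Hence $\bw+\bp\le\Theta\bI$ and $\bI\ge\kappa$. By \eqref{gauss}, the functions
$\e^\Phi|\nabla^ju|^2$ are bounded by $C\exp(-|x|^2/6t+C|x|+C\rho)$. So for a
suitable $C$, the region $|x|\ge C\rho$ contributes at most $1$, hence at most
$C\bI$, to each integral below. In the remaining region $|\nabla P|\le C$. In
particular
\begin{equation}\label{cross}
 \Bigl|\int\e^\Phi\Bigl(\frac y{2\rho}\cdot\nabla_yu\Bigr)\cdot u_1\Bigr|\le
 C_1\sqrt\Theta\;\bI~.
\end{equation}

{\em Step 2: concentration.} Let $b_1=b+\gamma^{-1}\log\bI$, so that
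$b_1\ge b-C$. We claim that
\begin{equation}\label{moment}
 \int\e^\Phi(P-b_1)^2|u_1|^2\le C(\log\rho)^2\,\bI+C\rho^2\bD~.
\end{equation}
We have $\e^\Phi=\bI\,\e^{\gamma(P-b_1)}$, and $\int|\nabla u|^2\le C\rho^C$ by
\eqref{gauss}. This takes care of the region $P\le b_1-C\log\rho$. The region
$|P-b_1|\le C\log\rho$ is clear.

If $x$ is invaded, then
$\e^{\Phi(x)}\le C\int\e^\Phi|u|^2\le C\bI$, because $\nabla u$ is bounded and
$\Phi$ is convex. So $|u|\le\epsilon$ on the support of $g=(P-b_1-C)_+$. We
multiply the equation $\dv(\e^\Phi\nabla u)=\e^\Phi(\nabla V(u)+F)$ by $g^2u$:
$$
 \int\e^\Phi\bigl(|\nabla(gu)|^2+g^2u\cdot\nabla V(u)\bigr)
 =\int\e^\Phi\bigl(|\nabla g|^2|u|^2-g^2u\cdot F\bigr)~.
$$
By \eqref{poincare} and the choice of $\epsilon$, the left side controls
$\int\e^\Phi(|\nabla(gu)|^2+|gu|^2)$. Since $g\le C\rho$ for $|x|\le C\rho$, we
get $\int\e^\Phi g^2|u_1|^2\le C\bI+C\rho^2\bD$. This proves \eqref{moment}.

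{\em Step 3: a lower bound on $\bp$.} We show that
\begin{equation}\label{plow}
 \bp\ge\Lambda\Theta\Bigl(\frac{11}{10}+C_1\sqrt\Theta\Bigr)\bI+\bE-C\bD~.
\end{equation}
Let ${\cal A}=\Delta_y+y\cdot\nabla_y/(2T)$, which is symmetric for the weight
$\omega$.

Suppose first that $\Theta\le\Theta_0$. We have
$F=(\gamma/c)^2(v_{\xi\xi}+cv_\xi)+{\cal A}v-\nabla V(v)$ and
$$
 \int\omega\la v_{\xi\xi}+cv_\xi,{\cal A}v\ra=\int\omega\|\nabla_yv_\xi\|^2\ge0~.
$$
Hence $\int\omega\|v_{\xi\xi}+cv_\xi\|^2\le C(\bD+\bI)$. The function
$\widetilde F$ of Corollary~\ref{weighted} is
$F+(1-\gamma^2/c^2)(v_{\xi\xi}+cv_\xi)$. Therefore
$$
 \bw\le C\delta^\alpha\Theta\bI+C\delta^{-1}(\bD+\Theta^2\bI)~.
$$
Choosing $\delta$ and then $\Theta_0$ small, we get $\bw\le\Theta\bI/10+C\bD$
and $C_1\sqrt{\Theta_0}\le1/10$. Now \eqref{plow} follows from \eqref{split}.

Suppose next that $\Theta\ge\Theta_0$. Then $\gamma$ lies in a compact subset of
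$(c_0,c)$, which contains no front speed. Let $a$ be the restriction of $u$ to
a line parallel to $\nu$, and $g=a''+\gamma a'-\nabla V(a)$. We claim that
$\|a'\|_{L^2_\gamma}\le C\|g\|_{L^2_\gamma}$. If $a$ has no invaded point, this
follows from \eqref{tail} after multiplication by $a$. Otherwise we place the
invasion point at the origin, and the same computation on $\real_+$ gives
$\|a'\|_{L^2_\gamma}\le C+C\|g\|_{L^2_\gamma}$. Moreover
$\|g\|_{L^2_\gamma}\ge\kappa$, since otherwise a sequence of such profiles would
converge locally to a front. This proves the claim. Now $F=g+{\cal A}u$, and
$$
 \int\e^\Phi g\cdot{\cal A}u=\int\e^\Phi\bigl(|\nabla_yu_1|^2
 +D^2V(u)\nabla_yu\cdot\nabla_yu\bigr)\ge-C\bp~.
$$
Thus $\bI\le C\int\e^\Phi|g|^2\le C(\bD+\bp)$, and \eqref{plow} holds if
$\Lambda_0$ is small.

{\em Step 4: conclusion.} A direct calculation gives
$$
 \Phi_t+\Delta\Phi+|\nabla\Phi|^2=\gamma'(P-b)+\gamma^2-\gamma b'+\frac n{2T}~.
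$$
We insert this in \eqref{monot}, and transform $\int\e^\Phi(P-b_1)e$ by
\eqref{stress} with $X=(P-b_1)\nu$. The result is
\begin{align*}
 \bE'={}&-\bD-\frac\bp T+\Bigl(\frac{C_2}T+\frac n{2T}+\gamma'(b_1-b)
 -\frac{\gamma'}\gamma\Bigr)\bE\\
 &+\frac{\Lambda\Theta}T\Bigl\{\bI+\int\e^\Phi\Bigl(\frac y{2\rho}\cdot\nabla_yu
 \Bigr)\cdot u_1+\int\e^\Phi(P-b_1)\,u_1\cdot F\Bigr\}~.
\end{align*}
By \eqref{moment}, the last integral contributes at most
$\bD/2+\Lambda\Theta\bI/(10T)$, provided $\Lambda\Theta$ is small and $\rho$ is
large. With \eqref{cross}, \eqref{plow} and $b_1-b\ge-C$, we arrive at
$$
 \bE'\le-\Bigl(\frac12-\frac CT\Bigr)\bD+\frac{C_2-C}T\,\bE~.
$$
This proves \eqref{claim}. Hence $\bE\le-1$ for all $t\ge t_0$.

By \eqref{odes}, the derivative of $\log(c^2-\gamma^2)$ with respect to
$\log\rho$ is $-\Lambda$. Thus $c-\gamma=\OO(t^{-3/4})$, and both $\rho$ and $b$
are equal to $ct+\OO(t^{1/4})$. By \eqref{tail}, the energy on a line is at
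least $-C\e^\Phi$ evaluated at its invasion point, and it is nonnegative if
there is no such point. The invaded points lie in $\{|x|\le ct+C\log t\}$, so
one of them satisfies $\Phi\ge-C\log t$. At this point
$$
 ct-Ct^{1/4}\le P\le|x|-\frac{|y|^2}{2|x|}+\frac{|y|^2}{4\rho}
 \le ct+C\log t-\kappa\frac{|y|^2}t~.
$$
Hence $|y|^2\le Ct^{5/4}$ and $x_1\ge ct-Ct^{1/4}$. \QED

\begin{corollary}\label{isotropy}
If $c_\inv>c_0$, the conclusion of Proposition~\ref{accel} holds for every
$\nu\in\sph$.
\end{corollary}

\proof Fix $\gamma_0$ with $c_0<\gamma_0<\min(c,c_\inv)$. Let $\Sigma$ be the set
of all $\nu$ such that $\bE_{\gamma_0,\nu}$ becomes negative. By
Lemma~\ref{apriori}b), $\Sigma$ is not empty. Let $\nu\in\Sigma$ and
$|\nu'-\nu|<1-\gamma_0/c$. The points given by Proposition~\ref{accel} satisfy
$x\cdot\nu'\ge\gamma't$ for some $\gamma'>\gamma_0$ and all large $t$. So
$\nu'\in\Sigma$, again by Lemma~\ref{apriori}b). Since $\sph$ is connected,
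$\Sigma=\sph$. \QED

\section{Position of the front}\label{position}

From now on $c_\inv>c_0$. For each $\nu\in\sph$ we use the weight
\begin{equation}\label{weight}
 \e^\Phi=\omega\,\e^{c(x_1-ct)}~,\qquad\omega=t^{n/2}\e^{|y|^2/4t}~,
\end{equation}
and we write $\|\cdot\|_\Phi$, $(\cdot,\cdot)_\Phi$ for the associated norm and
scalar product. By \eqref{gauss},
\begin{equation}\label{local}
 \e^\Phi|\nabla^ju|^2\le Ct^C\exp\bigl(-|x-ct\nu|^2/5t\bigr)~.
\end{equation}
So the complement of $\Omega_\nu=\{|x-ct\nu|\le t^{3/5}\}$ contributes less than
any power of $1/t$ to our integrals.

Let $v(\xi,y,t)=u(ct+\xi,y,t)$, $\bw=\int\omega w\d y$ and
$\bM=\int\omega\MM[v]\d y$. Then $\bE=\bw+\bp$, $\bM\approx\|u\|_\Phi^2$,
$\bI\le C(\bM+\bE)$, and $\|G\|_\Phi^2\le C\bw$. From \eqref{stress},
\eqref{monot} and Lemma~\ref{mass} we obtain
\begin{equation}\label{evol}
 c\bE=(u_1,F)_\Phi~,\qquad\bE'=\frac nt\bE-\bD-\frac\bp t~,\qquad
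 \bM'=\frac nt\bM-c^2\bE+(G,F)_\Phi~.
\end{equation}
We define the {\em frequency} $q$, and the quantities $S$, $s$, $\Gamma$, by
$$
 q=\frac{c^2\bE}\bM~,\qquad S=F-\frac qc\,u_1~,\qquad
 s=\frac{t^2\|S\|_\Phi^2}\bM~,\qquad\Gamma=\nabla_yu-\frac y{ct}\,u_1~.
$$
For a spherical front of radius $R(t)$ one would have $q\simeq n/t$, and
$\Gamma$ would nearly vanish.

\begin{proposition}\label{freq}
There exist $\beta>0$, $C_3>0$ and $t_1$ such that the function
$k=tq-n+C_3t^{-\beta}$ satisfies, for all $\nu\in\sph$ and $t\ge t_1$,
\begin{gather}
 |tq-n|\le k\le C~,\qquad k'\le-\kappa s/t~,\label{k1}\\
 \Bigl|\frac{t\|\Gamma\|_\Phi^2}\bM-\frac{2k}{c^2}\Bigr|
 +\bigl|t(\log\bM)'+k\bigr|\le Ct^{-\beta}(1+s)~.\label{k2}
\end{gather}
Moreover $t^{-C}\le\bM\le C$, and $\bM$ has a limit $\bM_\infty(\nu)\ge0$ as
$t\to\infty$.
\end{proposition}

\proof By \eqref{evol} and \eqref{Gprop},
$$
 c^2\bD=c^2\|S\|_\Phi^2+q^2(2\bM-\bI)~,\qquad
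 (G,F)_\Phi=(G,S)_\Phi+q(\bI-\bM)~.
$$
When we differentiate $q$, the terms involving $\bI$ cancel, and we find
\begin{equation}\label{qdot}
 q'=-\frac qt+\frac1\bM\Bigl(-c^2\|S\|_\Phi^2-q\,(G,S)_\Phi+\frac{c^2\bw}t\Bigr)~.
\end{equation}
Suppose that $q\le t^{-2/3}$. Corollary~\ref{weighted} with $T=t$ and
$\delta=t^{-1/2}$ gives
\begin{equation}\label{wsmall}
 \bw\le Ct^{-\beta}q\bM+Ct^{1/2}\|S\|_\Phi^2~,\qquad\beta=\min(\alpha/2,1/6)~.
\end{equation}
Also $q|(G,S)_\Phi|\le c^2\|S\|_\Phi^2/4+C\bw/t$. For $t$ larger than a constant
independent of $\nu$, it follows that
\begin{equation}\label{qineq}
 q'\le-(1-Ct^{-\beta})\frac qt-\frac{c^2s}{2t^2}~.
\end{equation}
In particular the condition $q\le t^{-2/3}$ persists.

For each $\nu$, one has $q<t^{-2/3}$ at arbitrarily large times. Otherwise
\eqref{evol} gives $\bD\ge c^2\bE^2/\bI\ge\kappa t^{-2/3}\bE$ for large $t$. Then
$\bE$, and also $\bM\le c^2t^{2/3}\bE$, are $\OO(\exp(-\kappa t^{1/3}))$. But
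$\bM\ge\exp(-Ct^{1/4})$ by Corollary~\ref{isotropy}, a contradiction. By
continuity in $\nu$ and compactness, \eqref{qineq} thus holds for all $\nu$
after a common time $t_1$.

It follows that $tq\le C$, and that $k_0=tq-n\ge-n$ satisfies
\begin{equation}\label{k0}
 k_0'\le-\kappa s/t+Ct^{-1-\beta}~,\qquad\int_{t_1}^\infty s\,\frac{{\rm d}t}t\le C~.
\end{equation}
By \eqref{wsmall}, $\bw+\bD\le Ct^{-1-\beta}(1+s)\bM$. Since
$|(G,F)_\Phi|\le C(\bw+\bD)$, we deduce from \eqref{evol} that
\begin{equation}\label{Mdot}
 |t(\log\bM)'+k_0|\le Ct^{-\beta}(1+s)~.
\end{equation}
Hence $\bM\ge t^{-C}$, and we may neglect the complement of $\Omega_\nu$.

Next we expand $\|\Gamma\|_\Phi^2$. In the cross term we use
$c\la v_\xi,\nabla_yv\ra=\la G,\nabla_yv\ra-\nabla_y(\MM[v])$ and integrate by
parts. With \eqref{Gprop}, this gives
$$
 \|\Gamma\|_\Phi^2=\frac{2k_0\bM}{c^2t}-2\bw+\frac1{c^2t}
 \Bigl(G,\ \frac{|y|^2}{ct}u_1-2y\cdot\nabla_yu\Bigr)_\Phi~.
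$$
Since $|y|\le t^{3/5}$ in $\Omega_\nu$ and $\bp\le C\bM/t$, the last term is at
most $Ct^{-13/10}(1+s)\bM$ in absolute value. Together with \eqref{Mdot}, this
proves \eqref{k2} for any choice of $C_3$.

It also shows that $k_0\ge-Ct^{-\beta}(1+s)$. By \eqref{k0},
$k_0(t)\ge k_0(t')-Ct^{-\beta}$ for $t'\in[t,2t]$. Averaging over $t'$ gives
$k_0(t)\ge-Ct^{-\beta}$. So \eqref{k1} holds if $C_3$ is large. Finally, by
\eqref{k2}, $\log\bM$ is nonincreasing up to a term whose derivative is
integrable, uniformly in $\nu$. \QED

\noindent{\bf Proof of Theorem~\ref{thm1}\,iii):} Let $\bar\xi(y)$ be the
invasion point of $v(\cdot,y,t)$, with $\bar\xi=-\infty$ if there is none. By
\eqref{tail}, $\|v\|^2\le Cw+C\e^{c\bar\xi}$. As $\bw\le C\bM/t$, we get
$\int\omega\e^{c\bar\xi}\d y\ge t^{-C}$. So some invaded point satisfies
$\Phi\ge-C\log t$. As at the end of the proof of Proposition~\ref{accel}, it
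satisfies $x\cdot\nu\ge ct-C\log t$. This holds uniformly in $\nu$, which proves
the assertion on the convex hull.

For the upper bound, fix a large time $t_2$. Replace $\omega$ in
\eqref{weight} by the heat kernel $(4\pi T)^{-n/2}\e^{-|y|^2/4T}$, where
$T=T_0+t_2-t$, and mark the corresponding quantities with a hat. Instead of
\eqref{evol} we find
$$
 \hat\bE'\le-\hat\bD+\hat\bE/T~,\qquad
 \hat\bM'=-c^2\hat\bE+(G,\hat F)_{\hat\Phi}\le-\frac{c^2}2\hat\bE+C_4\hat\bD~.
$$
If $T_0=2C_4/c^2$, then $\hat\bM+C_4\hat\bE$ is nonincreasing for $t\le t_2$. At
time $t_2/2$ it is at most $Ct_2^{-n}(\bM+\bE)\le Ct_2^{-n}$. Thus
$\int_{|y|\le1}\|v\|^2\le Ct_2^{-n}$ on $[t_2-1,t_2]$. Interior estimates give
$|u(r\nu,t_2)|^2\le Ct_2^{-n}\e^{-c(r-ct_2)}=C\e^{-c(r-R(t_2))}$. \QED

\section{Local convergence to a travelling front}\label{conv}

The limit $\bM_\infty(\nu)$ is positive exactly when $k/t$ is integrable in
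time. To prove that this holds for almost all $\nu$, we compare the
dissipations in neighboring directions. An index now indicates the direction,
and $\bar k$, $\bar s$ denote the averages over $\sph$.

We have $S_\nu=S(\nu,tq_\nu-n)$, where
$$
 S(\nu,\lambda)=u_t+\frac x{2t}\cdot\nabla u+\Bigl(c-\frac{x\cdot\nu}{2t}
 -\frac{n+\lambda}{ct}\Bigr)\nu\cdot\nabla u~.
$$
Let $\nu'=\nu\cos\vartheta+\tau\sin\vartheta$, where $\tau$ is a unit vector
orthogonal to $\nu$ and $0\le\vartheta\le A/\sqrt t$. Let $\lambda,\lambda'$ be
bounded and $|x-ct\nu|\le2t^{3/5}$. Denote by $B$ and $B'$ the coefficients of
$\nu\cdot\nabla u$ and $\nu'\cdot\nabla u$ in $S(\nu,\lambda)$ and
$S(\nu',\lambda')$. Then $B'=c/2+\OO(t^{-2/5})$, and
$$
 B'\cos\vartheta-B=-\frac{\vartheta\,\tau\cdot y}{2t}+\frac{\lambda-\lambda'}{ct}
 +\OO(t^{-7/5})~.
$$
In the coordinates attached to $\nu$ we therefore have
\begin{equation}\label{twocenter}
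 S(\nu',\lambda')-S(\nu,\lambda)=\frac{c\vartheta}2\,\tau\cdot\Gamma
 +\frac{\lambda-\lambda'}{ct}\,u_1+\OO\bigl(t^{-9/10}|\nabla_yu|+t^{-7/5}|u_1|\bigr)~.
\end{equation}
The remainder, whose constant depends on $A$, has squared norm
$\OO(t^{-14/5}\bM_\nu)$.

\begin{lemma}\label{decay}
For a smaller $\beta>0$, one has
$\bar k(t)+\int_t^\infty\bar s(t')\d t'/t'\le Ct^{-\beta}$.
\end{lemma}

\proof Take $\vartheta=A/\sqrt t$, with $A\ge1$ to be chosen and $t$ large.
Constants depending on $A$ are denoted by $C_A$. We have
$$
 \Phi_{\nu'}-\Phi_\nu=(x\cdot\nu'-x\cdot\nu)
 \Bigl(c-\frac{x\cdot\nu+x\cdot\nu'}{4t}\Bigr)~.
$$
In $\Omega_\nu$ the second factor lies in $[0,c]$, and the first one equals
$(\tau\cdot y)\sin\vartheta+\OO(A^2)$. This has two consequences. First,
$\e^{\Phi_\nu}\le C_A\e^{\Phi_{\nu'}}$ in $\Omega_\nu\cap\{\tau\cdot y\ge0\}$.
Second, the two weights are comparable in $\Omega_\nu\cap\{|y|\le C\sqrt t\}$.
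By \eqref{hardy} and $\bp\le C\bM/t$, this last set carries half of
$\|u\|_{\Phi_\nu}^2$ if $C$ is large. So $\bM_\nu\le C_A\bM_{\nu'}$, and by
symmetry $\bM_{\nu'}\le C_A\bM_\nu$.

We solve \eqref{twocenter} for $\tau\cdot\Gamma$, and integrate its square
against $\e^{\Phi_\nu}$ over $\Omega_\nu\cap\{\tau\cdot y\ge0\}$. Then we sum over
$\tau=\pm\tau_1,\dots,\pm\tau_n$, where $(\tau_i)$ is an orthonormal basis of
$\nu^\perp$. Using \eqref{k2}, and $|tq-n|^2\le Ck$, we obtain
$$
 A^2k_\nu\le C\Bigl(k_\nu+\sum_{\nu'}k_{\nu'}\Bigr)
 +C_A\Bigl(s_\nu+\sum_{\nu'}s_{\nu'}+t^{-\beta}\Bigr)~,
$$
where $C$ does not depend on $A$. We average over all orthonormal frames
$(\nu,\tau_1,\dots,\tau_n)$. Each $\nu'$ is then uniformly distributed on
$\sph$. If $A$ is large, we conclude that $\bar k\le C(\bar s+t^{-\beta})$. By
\eqref{k1},
$$
 \bar k'\le-\kappa\bar s/t\le-\kappa\bar k/t+Ct^{-1-\beta}~,
$$
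and the lemma follows. \QED

By \eqref{k2} and Lemma~\ref{decay}, $\log\bM_\infty\in L^1(\sph)$. In
particular $\bM_\infty>0$ almost everywhere.

\medskip\noindent{\bf End of the proof of Theorem~\ref{thm1}:} Let
$U(\xi,\theta,t)=u((R(t)+\xi)\theta,t)$. We regard it as an element of the space
${\cal H}=L^2(\real\times\sph,\e^{c\xi}\d\xi\d\theta)$. Write $r=R(t)+\xi$ and
$x=r\theta$. By \eqref{gauss}, the region $|r-ct|\ge t^{3/5}$ is negligible. In
its complement,
\begin{equation}\label{measures}
 \e^{c\xi}\d\xi\d\theta\approx\e^{c(r-ct)}\d x\approx
 \Bigl(\int_{|\nu-\theta|\le t^{-1/2}}\e^{\Phi_\nu(x,t)}\d\nu\Bigr)\d x~.
\end{equation}

At the point $x$ we have $U_t=u_t+R'(t)\,\theta\cdot\nabla u=S(\theta,0)$. We
apply \eqref{twocenter} with $\nu'=\theta$, for each $\nu$ in \eqref{measures}.
Since $\bM_\nu\le C$, Proposition~\ref{freq} gives
$$
 \|U_t\|_{\cal H}^2\le Ct^{-2}(\bar s+\bar k+t^{-\beta})~.
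$$
By Lemma~\ref{decay} and the Cauchy--Schwarz inequality on dyadic intervals,
\begin{equation}\label{length}
 \int_t^\infty\|U_t(t')\|_{\cal H}\d t'\le Ct^{-\beta/2}~.
\end{equation}
Thus $U$ converges in ${\cal H}$ to a limit $\phi_\theta(\xi)$, at the rate stated
in ii). Moreover, \eqref{length} implies that
$\int^\infty\|U_t(\cdot,\theta,t)\|\d t<\infty$ for almost every $\theta$. For
such $\theta$, $U(\cdot,\theta,t)\to\phi_\theta$ in $L^2_c$, hence locally
uniformly.

Let $\nabla^\perp u(x)$ be the component of $\nabla u$ orthogonal to $x$. For
$\nu$ as in \eqref{measures},
$$
 |\nabla^\perp u|\le|\nabla_yu-yu_1/x_1|\le|\Gamma|+Ct^{-9/10}|u_1|~.
$$
By \eqref{k2} and Lemma~\ref{decay}, $\|\nabla^\perp u\|_{\cal H}^2$ is therefore
integrable in time. By Fubini's theorem, for almost every $\theta$ and every
integer $L$,
$$
 \int^\infty\int_{|x|\le L}|\nabla^\perp u|^2(R(t)\theta+x,t)\d x\d t<\infty~.
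$$
The integrand is uniformly Lipschitz, so it tends to zero. Together with the
convergence along the ray, this shows that
$u(R(t)\theta+x,t)\to\phi_\theta(x\cdot\theta)$ locally uniformly. Since
$R'(t)\to c$, the function $\phi_\theta(x\cdot\theta-ct)$ solves \eqref{equ}. As
$\phi_\theta$ is bounded and belongs to $L^2_c$, the differential equation
implies that it belongs to $H^1_c$. Hence $\phi_\theta\in\FF$.

It remains to exclude $\phi_\theta=0$. Let
$\mu(\theta,t)=\|U(\cdot,\theta,t)\|^2$, which converges in $L^1(\sph)$ to
$\|\phi_\theta\|^2$. In $\Omega_\nu$ we have
$\e^{\Phi_\nu}\le Ct^{n/2}\e^{c(r-ct)}\e^{-\kappa t|\theta-\nu|^2}$. With
\eqref{measures}, this gives
$$
 \kappa t^{n/2}\!\int_{|\theta-\nu|\le t^{-1/2}}\!\mu\d\theta-o(1)\le\bM_\nu(t)\le
 Ct^{n/2}\!\int_\sph\e^{-\kappa t|\theta-\nu|^2}\mu\d\theta+o(1)~.
$$
Up to constant factors, both kernels are approximate identities. Passing to
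the limit in $L^1(\sph)$, we find $\|\phi_\nu\|^2\approx\bM_\infty(\nu)$ almost
everywhere. So $\phi_\theta$ is a front for almost every $\theta$. By
Lemma~\ref{coerc} we can write
$\phi_\theta=\phi_{j(\theta)}(\cdot-\xi_0(\theta))$, and then
$c\,\xi_0=\log\bM_\infty+\OO(1)$. Hence $\xi_0$ is integrable and bounded from
above. \QED

\begin{remark}\label{example}{\rm
Exceptional directions occur already for $N=1$, when solutions change sign.
Let $V(0)=0$ and $V'(u)=u(u^2-a^2)(u^2-1)$, with $0<a^2<1/3$. Then $0$ is a
nondegenerate local minimum, and the only critical points with $V<0$ are the
global minima $\pm1$. Every front invading $0$ converges at $-\infty$ to one of
them. The solutions of the linearized equation which decay at $+\infty$ form a
line. So H1 and H2 hold.

Take $\gamma\in(c_0,c)$ and a smooth compactly supported profile $g$ with
$\EE_\gamma[g]<0$. Let $\chi$ be a radial cutoff on $\real^n$, equal to $1$ on
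$B_L$ and to $0$ outside $B_{L+1}$, with gradient bounded independently of $L$.
Let $y_0=(L+2,0,\dots,0)$ and
$$
 u_0(x_1,y)=g(x_1)\bigl(\chi(y-y_0)-\chi(y+y_0)\bigr)~.
$$
The energy \eqref{flat} of $u_0$ in the direction of the $x_1$-axis is
$2|B_L|\,\EE_\gamma[g]+\OO(L^{n-1})$, which is negative for large $L$. So
Theorem~\ref{thm1} applies. But $u$ is odd in $y_1$, and vanishes on the
hyperplane $\{y_1=0\}$ for all times. In the directions of this hyperplane the
solution approaches no front, whatever shift is used.}
\end{remark}

\end{document}
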